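\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{question*}{Question}
\newtheorem*{claim*}{Claim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\htop}{h_{\operatorname{top}}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Homeomorphisms of zero entropy in isotopy classes of simply connected manifolds}
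\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every diffeomorphism of a closed simply connected manifold of dimension at least four is isotopic to a homeomorphism whose non-wandering set is a single point. This homeomorphism and its inverse are differentiable everywhere, and are $C^\infty$ away from that point. In particular, Shub's entropy inequality fails for homeomorphisms of four-manifolds, including K3 surfaces. It therefore holds for all homeomorphisms exactly in dimensions at most three. We also give a bi-Lipschitz counterexample in dimension four.
\end{abstract}

\section{Introduction}

Topological entropy changes under isotopy, but the topology of a map can keep it from being small. For a continuous self-map $f$ of a closed manifold $M$, let $\spr(f)$ be the spectral radius of $f_*$ on $H_*(M;\RR)$. In 1974 Shub \cite{shub} conjectured that
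\begin{equation}\label{eq:shub}
\htop(f)\geq\log\spr(f)
\end{equation}
when $f$ is $C^1$, and Yomdin \cite{yomdin} proved this when $f$ is $C^\infty$. Manning showed that in low dimensions no smoothness is needed.

\begin{theorem*}[\cite{manning}]
Every homeomorphism of a closed manifold of dimension at most three satisfies \eqref{eq:shub}.
\end{theorem*}

On the other hand, Pugh \cite{pugh} described a homeomorphism of a closed $8$-manifold with finite non-wandering set and $\spr(f)>1$. These two results leave the following question.

\begin{question*}
In which dimensions does \eqref{eq:shub} hold for all homeomorphisms? More generally, which isotopy classes of a simply connected manifold force their homeomorphisms to have positive entropy?
\end{question*}

The topology of the manifold can replace smoothness. Inequality \eqref{eq:shub} holds for all continuous maps of tori \cite{mis-prz} and of nilmanifolds \cite{mar-prz}. On surfaces, a pseudo-Anosov map, which is smooth off a finite set, minimizes entropy among all homeomorphisms in its class \cite{flp}. In class $C^1$, the inequality holds for diffeomorphisms away from homoclinic tangencies \cite{lvy}, while a non-invertible counterexample has recently been announced \cite{openai}.

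For simply connected manifolds, recent work has concerned smooth representatives. Farb and Looijenga \cite{farb-looijenga} found diffeomorphisms of pseudo-Anosov type on K3 surfaces which minimize entropy among the $C^\infty$ maps in their class. Wang and Wilkinson \cite{ww1,ww2,ww3} studied the sharpness of \eqref{eq:shub} for Kummer mapping classes, for rational surfaces and in dimension at least six. The homological lower bound in this setting comes from Yomdin's theorem. To our knowledge, it has not been decided whether the bound persists for homeomorphisms of four-manifolds.

In this paper we answer the first question, and we answer the second for all classes that contain a diffeomorphism. Manifolds and diffeomorphisms are $C^\infty$. Isotopies are through homeomorphisms unless they are called smooth. We write $\Omega(g)$ for the non-wandering set of $g$. A homeomorphism is \emph{smooth off $p$} if it fixes $p$ and restricts to a diffeomorphism of $M\setminus\{p\}$.

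\begin{theoremalph}\label{Thm:main}
Let $f$ be a diffeomorphism of a closed simply connected manifold $M$ of dimension $d\geq4$. Then $f$ is isotopic to a homeomorphism $g$ such that, for some $p\in M$:
\begin{enumerate}
\item $g$ is smooth off $p$, and both $g$ and $g^{-1}$ are differentiable at $p$;
\item $\Omega(g)=\{p\}$, and hence $\htop(g)=0$.
\end{enumerate}
Moreover, every $h\in[0,\infty)$ is the topological entropy of a homeomorphism which is isotopic to $f$ and satisfies item 1.
\end{theoremalph}

A K3 surface is a simply connected four-manifold, and it has diffeomorphisms with $\spr(f)>1$; see for example \cite{farb-looijenga}. Products with the identity of a torus give examples in higher dimensions. Together with Manning's theorem, we obtain the following.

\begin{corollary*}
A K3 surface carries a homeomorphism $g$ with $\htop(g)=0$ and $\spr(g)>1$. Inequality \eqref{eq:shub} holds for all homeomorphisms of all closed $d$-manifolds if and only if $d\leq3$.
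\end{corollary*}

The word ``differentiable'' in Theorem~\ref{Thm:main} cannot be replaced by $C^1$. Indeed, a $C^1$ map whose iterates have unbounded Lefschetz numbers has infinitely many periodic points \cite{ss-lefschetz}. On a simply connected four-manifold these numbers are unbounded whenever $\spr(f)>1$. Our results do not decide whether \eqref{eq:shub} itself holds for $C^1$ diffeomorphisms in dimension four.

The classical way to simplify the dynamics in an isotopy class is to cancel intersections of handles \cite{ss-homology}. This relies on the Whitney trick, which is not available for smooth four-manifolds. Besides, no cancellation removes the intersections that homology requires. We keep all the intersections instead. We join the resulting horseshoes to a sink by an invariant family of trees, drawn inside the unstable manifolds, and then collapse this family to a point.

Our second result provides an example with bounded derivative, on one particular manifold.

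\begin{theoremalph}\label{Thm:lipschitz}
There are a closed simply connected four-manifold $M$ and a bi-Lipschitz homeomorphism $g$ of $M$ such that $\Omega(g)$ consists of four points, $g$ is a diffeomorphism off these points, and $\spr(g)\geq(3+\sqrt5)/2$.
\end{theoremalph}

The proof of Theorem~\ref{Thm:main} starts from the fitted diffeomorphisms of Smale \cite{smale} and Shub--Sullivan \cite{ss-homology}, and ends with the shrinking argument of Brown \cite{brown}. The idea of merging recurrent points by collapsing an invariant tree appears in the work of Buhovsky, Humili\`ere and Seyfaddini \cite{bhs}, where the tree passes through finitely many fixed points. Here it has to pass through all the horseshoes. The proof of Theorem~\ref{Thm:lipschitz} follows Pugh's idea of coning off the dynamics and pushing every orbit to a cone point.

\subsection{Proof of main theorems}

We deduce Theorem~\ref{Thm:main} from two propositions. The first gives the dynamics and the second gives the differentiability. They are linked by the following notion.

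Let $p$ be a fixed point of a homeomorphism $g$. Identify a neighborhood of $p$ smoothly with the closed unit ball $\BB\subset\RR^d$, so that $p=0$. Let $R$ be the identity or the reflection in a hyperplane, and let $\nu$ be a unit vector with $R\nu=\nu$. Let $S\subset S^{d-1}$ be a closed spherical cap centered at $\nu$, with radius in $(0,\pi/2)$. For $0<r<1$, the set
$$
C=\{s\omega:\ 0\leq s\leq r,\ \omega\in S\}
$$
is a \emph{contracting cone} of $g$ at $p$ if $g(x)=Rx/2$ for all $x\in C$.

\begin{proposition}\label{Prop:collapse}
Let $M$ and $f$ be as in Theorem~\ref{Thm:main}. Then $f$ is isotopic to a homeomorphism $g_0$ which is smooth off a point $p$, has a contracting cone at $p$, and satisfies $\Omega(g_0)=\{p\}$.
\end{proposition}

\begin{proposition}\label{Prop:differentiable}
Let $g_0$ be a homeomorphism which is smooth off $p$ and has a contracting cone at $p$. Then there is a homeomorphism $\Psi$, smooth off $p$ and isotopic to the identity, such that $\Psi g_0\Psi^{-1}$ and its inverse are differentiable at $p$.
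\end{proposition}

Proposition~\ref{Prop:collapse} is proved in Section~\ref{Sec:collapse}. Proposition~\ref{Prop:differentiable} and Theorem~\ref{Thm:lipschitz} are proved in Section~\ref{Sec:regularity}.

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Take $g_0$ from Proposition~\ref{Prop:collapse} and conjugate it as in Proposition~\ref{Prop:differentiable}. The result satisfies items 1 and 2, since the entropy of a homeomorphism is that of its restriction to the non-wandering set.

For the last assertion we modify $g_0$ inside its contracting cone $C$. Choose a closed round ball $N\subset\inte(C/2)$ centered on the ray through $\nu$. Choose a smooth $R$-invariant function $\kappa:\RR^d\to[0,1]$ which vanishes exactly on $N$ and equals $1$ outside a compact subset of $\inte(C/2)$. Let $\eta$ be the time-one map of the vector field $-(\log2)\kappa(x)x$. Then $2\eta$ is a diffeomorphism with compact support in $\inte C$.

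Let $\zeta_t$ be a smooth flow of positive entropy which is supported in $\inte N$ and commutes with $R$. One can use a suspended horseshoe in a small ball, together with a disjoint mirror copy if $R$ is a reflection. Extend $2\eta$ and $\zeta_t$ to $M$ by the identity, and put
$$
g_t=g_0\circ(2\eta)\circ\zeta_t,\qquad t>0.
$$
Since $C$ is a topological ball, $g_t$ is isotopic to $g_0$ by the Alexander trick.

On $C$ we have $g_t=R\eta\zeta_t$, so $g_t(C)\subset C$. A recurrent point outside $C$ would never enter $C$, so it would be recurrent for $g_0$, which is impossible. Along an orbit in $C\setminus(N\cup\{p\})$ the norm strictly decreases. Thus all recurrent points lie in $N\cup\{p\}$. On $N$ we have $g_t^2=\zeta_{2t}$. The variational principle now gives $\htop(g_t)=t\,\htop(\zeta_1)$, which takes every value in $(0,\infty)$. Finally, $g_t=g_0$ near $p$, so Proposition~\ref{Prop:differentiable} applies to $g_t$ with a shorter cone.
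\end{proof}

\section{Collapsing the non-wandering set}\label{Sec:collapse}

This section is devoted to Proposition~\ref{Prop:collapse}. We begin with the known results that we need.

\subsection{Preliminaries of fitted diffeomorphisms}

A \emph{handle of index $k$} is a smoothly embedded copy $H$ of $D^k\times D^{d-k}$. The discs $D^k\times\{v\}$ are its \emph{u-discs}, and the discs $\{u\}\times D^{d-k}$ are its \emph{s-discs}. In a handle decomposition of $M$, the handles have disjoint interiors and handles of the same index are disjoint. The next definition records only the properties of fitted diffeomorphisms that we use.

\begin{definition}
A diffeomorphism $F$ is \emph{fitted} to a handle decomposition if the following hold.
\begin{itemize}
\item[(F1)] For handles $H,H'$ of the same index $k$, the set $H\cap F^{-1}(H')$ is a finite disjoint union of sets $D_e\times D^{d-k}$, called the \emph{branches} from $H$ to $H'$. Here $D_e\subset\inte D^k$ is a smooth closed $k$-disc. On the branch $e$ we have
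$$
F(u,v)=(\alpha_e(u),\beta_e(v)),
$$
where $\alpha_e:D_e\to D^k$ is an expanding diffeomorphism and $\beta_e$ is a contracting embedding of $D^{d-k}$ into its interior.
\item[(F2)] $F$ satisfies Axiom A and the strong transversality condition. Moreover $\Omega(F)=\Lambda_0\cup\dots\cup\Lambda_d$, where $\Lambda_k$ is the maximal invariant set in the union of the handles of index $k$.
\end{itemize}
\end{definition}

\begin{theorem}[\cite{smale,ss-homology}; see also {\cite[Chapter 4]{franks}}]\label{Thm:fitting}
Let $\varphi_t$ be a Morse--Smale gradient flow on a closed manifold $M$. Let $f$ be a diffeomorphism such that $f(W^u(q))$ is transverse to $W^s(q')$ for all rest points $q,q'$ of the flow. Then $f$ is smoothly isotopic to a diffeomorphism fitted to a handle decomposition which has one handle $H_q$ of index $\dim W^u(q)$ for each rest point $q$. If $q$ and $q'$ have the same index, the number of branches from $H_q$ to $H_{q'}$ is $\#\big(f(W^u(q))\cap W^s(q')\big)$.
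\end{theorem}

The fitting in \cite{ss-homology} is applied to a map which preserves the filtration by handles. For large $T$, the map $\varphi_Tf\varphi_T$ is such a map, and it has the same intersection numbers as $f$.

We note some consequences of the definition. For $x\in\Lambda_k$, the u-disc and the s-disc through $x$ are local unstable and stable manifolds of $x$. In a given handle, the set of $v$ for which $D^k\times\{v\}$ meets $\Lambda_k$ is compact. It is also totally disconnected, because for each $n$ it is covered by the disjoint discs $\beta_{e_1}\cdots\beta_{e_n}(D^{d-k})$, whose diameters tend to zero. The same holds for the s-discs. Finally, as for every Axiom A diffeomorphism \cite{bowen},
\begin{equation}\label{eq:phase}
M=\bigcup_{x\in\Omega(F)}W^s(x).
\end{equation}

We also use three facts about topological dimension. They are contained in Theorems III 2, VI 7 and IV 4 of \cite{hw} and their corollaries.
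\begin{itemize}
\item[(D1)] A separable metric space which is a countable union of closed sets of dimension at most $m$ has dimension at most $m$.
\item[(D2)] If a compact metric space maps continuously to a totally disconnected compact metric space, with fibers of dimension at most $m$, then it has dimension at most $m$.
\item[(D3)] A set of dimension at most $k-2$ does not disconnect a connected $k$-manifold.
\end{itemize}

\subsection{Trees in unstable manifolds}

Simple connectivity is used only in the next lemma, which removes the saddles of index one.

\begin{lemma}\label{Lem:model}
The diffeomorphism $f$ is smoothly isotopic to a fitted diffeomorphism $F$ with $\Lambda_1=\emptyset$ and with a single handle $\BB$ of index $0$. On $\BB$ we have $F(x)=Rx/2$, where $R$ is the identity or a reflection.
\end{lemma}

\begin{proof}
Choose a Morse--Smale gradient flow with a single sink $q_0$. Let $K$ be the union of $q_0$ and the one-dimensional unstable manifolds. Let $N\subset W^s(q_0)$ be a small closed ball around $q_0$ with boundary transverse to the flow. Then $K\setminus\inte N$ is a finite union of disjoint properly embedded arcs in $M\setminus\inte N$.

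By the disc theorem \cite[Chapter 8]{hirsch}, we may assume that $f(N)=N$. The manifold $M\setminus\inte N$ is simply connected. So the images of the arcs under $f$ are homotopic, relative to their ends, to disjoint embedded arcs in a collar of $\partial N$ contained in $W^s(q_0)$. Since $d\geq4$, a generic such homotopy is an isotopy. By isotopy extension we may therefore assume that $f(K)\subset W^s(q_0)$.

This inclusion survives a small perturbation which achieves the transversality required in Theorem~\ref{Thm:fitting}. It implies $f(W^u(q))\cap W^s(q')=\emptyset$ when $q$ and $q'$ have index one. We obtain a fitted diffeomorphism $F$ with one handle $\BB$ of index $0$ and with no branches of index one. Hence $\Lambda_1=\emptyset$.

The map $F$ embeds $\BB$ in its interior. By the disc theorem there is a diffeomorphism $\xi$, smoothly isotopic to the identity and supported in $\inte\BB$, such that $\xi F(x)=Rx/2$ on $\BB$. Replacing $F$ by $\xi F$ changes no orbit before it enters $\inte\BB$, and all orbits in $\BB$ then converge to $0$. So the new map is still fitted.
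\end{proof}

From now on $F$ is fixed. Let $p=0\in\BB$ be its sink, and let $\Lambda=\Lambda_2\cup\dots\cup\Lambda_d$. Thus $\Omega(F)=\{p\}\cup\Lambda$.

Consider the u-discs of index $k$ which meet $\Lambda_k$, for $2\leq k\leq d$. Let $\cY$ be the space of their second coordinates, taken as a disjoint union over the handles. It is compact and totally disconnected. For $y\in\cY$ let $\Delta_y=D^k\times\{y\}$ be the corresponding disc, and put
$$
\cD=\bigcup_{y\in\cY}\Delta_y .
$$
The discs $\Delta_y$ are pairwise disjoint, since discs of different indices lie in the unstable sets of different $\Lambda_k$. The set $\cD$ is compact, contains $\Lambda$, and misses $\inte\BB$.

By (F1), each $F^{-1}(\Delta_{y'})$ is a disc $D_e\times\{y\}$ in the interior of some $\Delta_y$, with $y'=\beta_e(y)$. We call it a \emph{hole} of $\Delta_y$. In particular $F^{-1}(\cD)\subset\cD$. For $y\in\cY$, the disc $D_e\times\{y\}$ is a hole exactly when $e$ begins an infinite forward path of branches. So the first coordinates of the holes of $\Delta_y$ depend only on the handle containing $\Delta_y$.

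Define a continuous direction map $\theta:W^s(p)\setminus\{p\}\to S^{d-1}$ by
$$
\theta(x)=R^n\frac{F^n(x)}{|F^n(x)|},\qquad\text{for any $n\geq0$ with }F^n(x)\in\BB .
$$
It does not depend on $n$, and it satisfies $\theta\circ F=R\theta$. If $R\nu=\nu$, then
$$
O=\{x\in W^s(p)\setminus\{p\}:\ \theta(x)\neq\nu\}
$$
is open and $F$-invariant. Our trees will be drawn in $O$, which keeps the direction $\nu$ free for the contracting cone.

\begin{lemma}\label{Lem:dimension}
There is a unit vector $\nu$ with $R\nu=\nu$ such that $\dim(\Delta_y\setminus O)\leq k-2$ for every disc $\Delta_y$ of index $k$.
\end{lemma}

\begin{proof}
Let $\cD_2$ be the union of the discs $\Delta_y$ of index two. By (D2), $\dim\cD_2\leq2$. For a unit vector $\nu$, put $J_\nu=\{s\nu:\ 1/2\leq s\leq1\}$.

\begin{claim*}
There is a unit vector $\nu$ fixed by $R$ such that no nondegenerate subarc of $J_\nu$ lies in one of the sets $F^n(\cD_2)$, $n\in\ZZ$.
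\end{claim*}

\begin{proof}[Proof of the claim]
Take a great $(d-2)$-sphere fixed pointwise by $R$. If the claim fails, this sphere is covered by the closed sets $\{\nu:\ [a,b]\nu\subset F^n(\cD_2)\}$, where $n\in\ZZ$ and $a<b$ are rational numbers in $[1/2,1]$. By Baire's theorem one of them has nonempty interior in the sphere. Then some $F^n(\cD_2)$ contains a cell of dimension $d-1\geq3$, a contradiction.
\end{proof}

Fix such a $\nu$ and a disc $\Delta=\Delta_y$ of index $k$. Let $\mathcal S_j$ be the union of the s-discs through the points of $\Lambda_j$. By \eqref{eq:phase}, and because $\Lambda_1=\emptyset$, the set $\Delta\setminus O$ is the union of the compact sets
$$
\Delta\cap F^n(J_\nu)\quad(n\in\ZZ)\qquad\text{and}\qquad
\Delta\cap F^{-n}(\mathcal S_j)\quad(n\geq0,\ j\geq2).
$$
A set of the first kind has dimension at most one. If $k=2$, it has dimension at most zero by the claim.

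A set of the second kind maps continuously to the totally disconnected space of s-discs through $\Lambda_j$. Each fiber is the intersection of $\Delta$ with a compact disc in a stable manifold of codimension $j$. By strong transversality, the fiber is empty or has dimension at most $k-j\leq k-2$. By (D2), the whole set has dimension at most $k-2$. The lemma now follows from (D1).
\end{proof}

\begin{lemma}\label{Lem:trees}
For each $y\in\cY$ there are a point $b(y)\in\partial\Delta_y$ and a compact set $T_y\subset\Delta_y\cap O$ with the following properties.
\begin{enumerate}
\item $T_y$ meets each hole $F^{-1}(\Delta_{y'})$ of $\Delta_y$ exactly in the point $F^{-1}(b(y'))$.
\item $T_y$ is a union of smooth embedded arcs $a_1,\dots,a_m$. The point $b(y)$ is an endpoint of $a_1$. For $i\geq2$, the arc $a_i$ meets $a_1\cup\dots\cup a_{i-1}$ exactly in one endpoint of $a_i$.
\item There is a finite partition of $\cY$ into clopen sets, each belonging to one handle, on each of which the first coordinates of $b(y)$ and of the arcs $a_i$ do not depend on $y$.
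\end{enumerate}
\end{lemma}

\begin{proof}
The sphere $\partial\Delta_y$ has dimension $k-1$, so it meets $O$ by Lemma~\ref{Lem:dimension}. Since $O$ is open and $\cY$ is compact and totally disconnected, we can choose $b(y)\in\partial\Delta_y\cap O$ with locally constant first coordinate.

Fix $y$. Let $P$ be obtained from $\Delta_y$ by removing the interiors of its holes. Let $c_1,\dots,c_m$ be the points $F^{-1}(b(y'))$ on the boundaries of the holes. They lie in $O$, because $O$ is invariant. As $k\geq2$, the interior of $P$ is connected. By Lemma~\ref{Lem:dimension} and (D3), the open subset $O\cap\inte P$ is connected too.

Hence there is a smooth embedded arc $\gamma_i$ from $c_i$ to $b(y)$ which lies in $O\cap\inte P$ except for its ends. Put $a_1=\gamma_1$. For $i\geq2$, let $a_i$ be the part of $\gamma_i$ from $c_i$ to its first point on $a_1\cup\dots\cup a_{i-1}$. This gives items 1 and 2 for this $y$.

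For all nearby parameters, the holes, the points $c_i$ and the point $b(y)$ have the same first coordinates. Since $O$ is open, the same arcs in $D^k$ serve for all these parameters. Passing to a finite clopen partition of $\cY$ gives item 3.
\end{proof}

We now assemble an invariant set from the trees. Put
$$
A=\bigcup_{y\in\cY}T_y,\qquad B=\{b(y):\ y\in\cY\},\qquad
I=\{p\}\cup\bigcup_{n\geq1}F^n(A),\qquad Z=I\cup\cD .
$$
The set $A$ is a compact subset of $W^s(p)$, so $F^n(A)$ converges uniformly to $p$. Thus $I$ and $Z$ are compact.

By item 1 we have $A\cap F^{-1}(\cD)=F^{-1}(B)$. Also $B\cap F^{-1}(\cD)=\emptyset$, since the holes lie in the interiors of the discs. For $n\geq2$ it follows that
$$
A\cap F^{-n}(\cD)=F^{-1}\big(B\cap F^{-(n-1)}(\cD)\big)=\emptyset .
$$
Since $B\subset A\subset\cD$, we conclude that
\begin{equation}\label{eq:intersections}
I\cap\cD=I\cap A=B,\qquad F^{-1}(I)=I\cup A .
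\end{equation}
In particular $F^{-1}(Z)\subset Z$. So the sets $Z_n=F^{-n}(Z)$ decrease, and
$$
X=\bigcap_{n\geq0}Z_n
$$
is a compact set with $F(X)=X$ and $\Omega(F)\subset X$.

The compact set $\theta(A)\cup R\theta(A)$ does not contain $\nu$. Choose a small closed cap $S$ centered at $\nu$ and disjoint from it. Then $C=\{s\omega:\ 0\leq s\leq1/2,\ \omega\in S\}$ is a contracting cone of $F$. It misses $\cD$ and every iterate of $A$. Therefore
\begin{equation}\label{eq:cone}
Z_n\cap C=\{p\}\qquad\text{for all }n\geq0 .
\end{equation}

\subsection{Proof of Proposition~\ref{Prop:collapse}}

We first show that the sets $Z_n$ can be pushed arbitrarily close to $p$.

\begin{definition}
Let $K\subset M$ be compact. A set $K'=K\cup\Phi(Q\times Y)$ is an \emph{elementary extension} of $K$ if:
\begin{itemize}
\item[--] $Q\subset\RR^k$ is compact, convex and contains $0$, and $Y\subset\RR^{d-k}$ is compact;
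\item[--] $\Phi$ is a diffeomorphism from a neighborhood of $Q\times Y$ onto an open subset of $M$;
\item[--] $K\cap\Phi(Q\times Y)=\Phi(\{0\}\times Y)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{Lem:push}
Let $K'$ be an elementary extension of $K$, and let $U\supset K'\setminus K$ and $W\supset K$ be open. Then there is a smooth isotopy $\psi_t$, starting at the identity and compactly supported in $U$, such that $\psi_1(K')\subset W$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $\Phi(u,y)\in W$ whenever $(u,y)\in Q\times Y$ and $|u|\leq\delta$. The compact set $\{(u,y)\in Q\times Y:\ |u|\geq\delta\}$ lies in $\Phi^{-1}(U\setminus K)$. Let $\chi\geq0$ be a smooth function which equals $1$ on this set and has compact support in $\Phi^{-1}(U\setminus K)$.

Transport the vector field $-\chi(u,y)(u,0)$ to $M$ by $\Phi$. Its flow fixes $K$. By convexity, the forward orbit of a point of $Q\times Y$ stays in $Q\times Y$. It enters $\{|u|\leq\delta\}$ after a uniformly bounded time and stays there. Rescaling time gives $\psi_t$.
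\end{proof}

\begin{lemma}\label{Lem:shrink}
Let $n\geq0$, and let $U\supset Z_n\setminus\{p\}$ and $V\ni p$ be open. Then there is a smooth isotopy $\psi_t$, starting at the identity and compactly supported in $U$, such that $\psi_1(Z_n)\subset V$.
\end{lemma}

\begin{proof}
After conjugating by $F^n$ we may assume that $n=0$. Let $Y$ run through the clopen partition in Lemma~\ref{Lem:trees}. We regard the arcs $a_i$ associated with $Y$ as subsets of $D^k$.

By \eqref{eq:intersections}, the set $Z$ is obtained from $I$ by finitely many elementary extensions: add the sets $D^k\times Y$, with the origin moved to the first coordinate of $b(y)$.

The set $F^{-1}(I)=I\cup A$ is also obtained from $I$ by finitely many elementary extensions: for each $Y$, add $a_1\times Y,\dots,a_m\times Y$ in this order. Indeed, a smooth embedded arc is a straight segment in suitable coordinates on a neighborhood. The condition on intersections follows from \eqref{eq:intersections} and item 2 of Lemma~\ref{Lem:trees}. Applying $F^{j+1}$, we see that $F^j(I)$ is obtained from $F^{j+1}(I)$ in the same way.

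Choose $j$ with $F^j(I)\subset V$. We have found a finite chain of elementary extensions
$$
F^j(I)=K_0\subset K_1\subset\dots\subset K_l=Z .
$$
Each $K_{i+1}\setminus K_i$ lies in $U$, since $p\in K_0$. Suppose that $\psi$ is the end of a smooth isotopy supported in $U$, and that $\psi(K_i)\subset V$. Lemma~\ref{Lem:push} with $W=\psi^{-1}(V)$ gives a diffeomorphism $\psi'$ of the same kind with $\psi\psi'(K_{i+1})\subset V$. The lemma follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:collapse}]
Fix a Riemannian metric. Let $V_0=M$, and for $j\geq1$ let $V_j$ be the open ball of radius $1/j$ around $p$. We construct a continuous path of diffeomorphisms $\pi_t$, $t\geq0$, which fix $C$ pointwise, and decreasing open neighborhoods $U_j$ of $X$ with $\pi_j(U_j)\subset V_j$.

Start with $\pi_0=\id$ and $U_0=M$. Given $\pi_j$ and $U_j$, choose $n$ with $Z_n\subset U_j$. By \eqref{eq:cone}, Lemma~\ref{Lem:shrink} applies with $U=U_j\setminus C$ and $V=\pi_j^{-1}(V_{j+1})$. Put $\pi_{j+t}=\pi_j\psi_t$ for $0\leq t\leq1$. Then $\pi_{j+1}(X)\subset V_{j+1}$. Choose $U_{j+1}\subset U_j$ inside the $1/(j+1)$-neighborhood of $X$, so that $\pi_{j+1}(U_{j+1})\subset V_{j+1}$.

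For $t\geq j$ we have $\pi_t=\pi_j$ outside $U_j$, and $\pi_t(U_j)=\pi_j(U_j)\subset V_j$. Hence $\pi_t$ converges uniformly to a continuous map $\pi$, with $\pi(X)=\{p\}$ and $\pi|_C=\id$.

On a compact subset of $M\setminus X$, the map $\pi$ agrees with $\pi_j$ for all large $j$. So on $M\setminus X$ it is an injective local diffeomorphism, and it omits the value $p=\pi_j(p)$ there. Its image contains $\pi_j(M\setminus U_j)\supset M\setminus V_j$ for every $j$. Thus
$$
\pi:M\setminus X\longrightarrow M\setminus\{p\}
$$
is a diffeomorphism.

Since $\pi$ is a quotient map and $F(X)=X$, there is a unique homeomorphism $g_0$ with $g_0\pi=\pi F$. It is smooth off $p$. It agrees with $F$ on $C$, because $F(C)\subset C$ and $\pi|_C=\id$. Every point of the open invariant set $M\setminus X$ is wandering for $F$, so $\Omega(g_0)=\{p\}$.

It remains to check the isotopy class. For $z=\pi_t(x)$ we have
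$$
\operatorname{dist}\big(\pi_tF\pi_t^{-1}(z),g_0(z)\big)\leq
\operatorname{dist}\big(\pi_tF(x),\pi F(x)\big)+\operatorname{dist}\big(g_0\pi(x),g_0\pi_t(x)\big).
$$
Both terms tend to zero uniformly in $x$. So the path $\pi_tF\pi_t^{-1}$ extends continuously to $t=\infty$, and it gives an isotopy from $F$ to $g_0$.
\end{proof}

\section{Regularity at the fixed points}\label{Sec:regularity}

In this section we prove Proposition~\ref{Prop:differentiable} and Theorem~\ref{Thm:lipschitz}.

\subsection{Proof of Proposition~\ref{Prop:differentiable}}

We slow down the radial motion, and we open up the contracting cone until it fills almost all directions.

\begin{proof}
Let $C$ be the contracting cone, with data $R,\nu,S,r$. On $\BB\setminus\{p\}$ use the coordinates $(t,\omega)\in[0,\infty)\times S^{d-1}$ given by $x=e^{-t}\omega$. For large $t$, write $g_0(t,\omega)=(t',\omega')$.

Put $t_0=\log(2/r)$. Since $g_0$ and $g_0^{-1}$ are continuous at $p$, there is an increasing sequence $t_j\to\infty$ such that both maps send $\{t\geq t_{j+1}\}$ into $\{t\geq t_j\}$. For $j\geq1$ it follows that
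$$
t_j\leq t<t_{j+1}\quad\Longrightarrow\quad t_{j-1}\leq t'<t_{j+2}.
$$
Let $\tau$ be a diffeomorphism of $[0,\infty)$ which is the identity near $0$ and satisfies $\tau(t_j)=t_0+\sqrt j$. Then, uniformly in $\omega$,
\begin{equation}\label{eq:slow}
\tau(t')-\tau(t)\longrightarrow0\qquad\text{as }t\to\infty .
\end{equation}

Let $\Theta_s$ be the flow on $S^{d-1}$ of the vector field $\omega\mapsto\langle\omega,\nu\rangle\omega-\nu$. It has speed at most one and commutes with $R$. As $s\to\infty$, it converges to $-\nu$ uniformly on the complement of $S$. Choose a smooth function $\rho$ which vanishes near $0$ and equals $\tau$ on $[t_0,\infty)$. Define
$$
\Psi(t,\omega)=\big(\tau(t),\Theta_{\rho(t)}(\omega)\big),
$$
with $\Psi(p)=p$ and $\Psi=\id$ outside $\BB$. This homeomorphism is smooth off $p$. Linear interpolation from $(\tau,\rho)$ to $(\id,0)$ gives an isotopy to the identity.

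Let $g=\Psi g_0\Psi^{-1}$, and let $z=\Psi(t,\omega)$ tend to $p$. By \eqref{eq:slow}, $|g(z)|/|z|\to1$. The directions of $g(z)$ and of $Rz$ are
$$
\Theta_{\tau(t')}(\omega')\qquad\text{and}\qquad\Theta_{\tau(t)}(R\omega).
$$
If $\omega\in S$, then $\omega'=R\omega$, so the distance between them is at most $|\tau(t')-\tau(t)|$. If $\omega\notin S$, then $R\omega\notin S$. In this case also $\omega'\notin S$, because $g_0$ is injective, $g_0(C)=C/2$ and $t'\geq t_0$. So both directions tend to $-\nu$.

In either case $g(z)=Rz+o(|z|)$. Since $|g(z)|/|z|\to1$, this also gives $g^{-1}(w)=Rw+o(|w|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:lipschitz}}

The manifold is assembled from four cones over $S^3$ around a central surface, as in the trisections of Gay and Kirby \cite{gay-kirby} and the multisections of Islambouli and Naylor \cite{islambouli-naylor}.

\begin{lemma}\label{Lem:knot}
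There are a decomposition $S^3=V\cup(\Sigma\times[0,\pi/2])\cup V'$ into compact connected pieces and a diffeomorphism $G$ of $S^3$ with the following properties.
\begin{enumerate}
\item $\Sigma$ is a closed connected surface, $\partial V=\Sigma\times\{0\}$ and $\partial V'=\Sigma\times\{\pi/2\}$.
\item $G$ preserves $V$ and $V'$, and it has the form $G_\Sigma\times\id$ on a slightly larger product $\Sigma\times(-\varepsilon,\pi/2+\varepsilon)$.
\item $G$ acts on $H_1(V;\RR)$ with spectral radius $(3+\sqrt5)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The figure-eight knot is fibered. Its fiber $P$ is a torus with one boundary circle. Its monodromy $\phi$ can be taken to be the identity near $\partial P$, and it acts on $H_1(P)$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The knot exterior is the mapping torus $P\times\RR/(x,s+1)\sim(\phi(x),s)$. On it put $G(x,s)=(\phi(x),s)$, and extend $G$ to $S^3$ by the identity.

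Let $V$ be $P\times[0,1/2]$, with its corners rounded in the region where $G$ is the identity. Then item 3 holds. Take a vector field pointing out of $V$ along $\Sigma=\partial V$, equal to $\pm\partial_s$ near the intersection of $\Sigma$ with the support of $G$. It is $G$-invariant near $\Sigma$, so its flow gives the required product neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:lipschitz}]
\emph{The manifold.}
Let $Q$ be the square $[0,1]^2$ without its vertices, with coordinates $(x,y)$. Let $E_h$ and $E_v$ be the unions of its horizontal and of its vertical open edges. Put
$$
M^\circ=(\Sigma\times Q)\cup(V\times E_h)\cup(V'\times E_v),
$$
glued along $\Sigma\times E_h$ and $\Sigma\times E_v$. Let $q:M^\circ\to Q$ be the projection to the second factor.

At each vertex use polar coordinates $(r,\omega)$, with $\omega\in[0,\pi/2]$ measured from the horizontal edge. Choose disjoint collars $E\times[0,\delta)$ of the four open edges, given by these polar coordinates near the vertices. Together with the product in Lemma~\ref{Lem:knot}, they define a smooth structure on $M^\circ$. For small $r_0$, the set $q^{-1}\{r<r_0\}$ at a vertex is $S^3\times(0,r_0)$, which we identify with a punctured ball in $\RR^4$. Filling in the four punctures gives a closed smooth four-manifold $M$.

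Let $\widehat G$ act by $G$ on the first factors. It is a diffeomorphism of $M^\circ$ with $q\widehat G=q$. Near each puncture it is the cone over $G$.

\emph{The homology.}
Let $W$ be the closure in $M$ of $q^{-1}\{y\leq1/2\}$. The segment $x=1/2$ cuts $W$ into two $\widehat G$-invariant pieces. Each piece is contractible, because the radial contraction of a quarter of the square to its vertex lifts to it. The intersection of the two pieces is $V$ with a collar attached. Hence $W$ is simply connected, and the Mayer--Vietoris sequence gives an equivariant isomorphism $H_2(W)\cong H_1(V)$.

The reflection $y\mapsto1-y$ shows that $M$ is the double of $W$ along its connected boundary. So $M$ is simply connected and retracts onto $W$. Thus $H_2(W)$ injects into $H_2(M)$, and $\spr(\widehat G)\geq(3+\sqrt5)/2$.

\emph{The dynamics.}
On each open edge choose a nowhere vanishing vector field $\xi_E$ which increases $x+y$ and equals $\pm r\partial_r$ near the ends. Extend it to the collar as a product. If $\delta$ is small, it still increases $x+y$ there.

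Let $\chi$ be a cut-off function of the collar coordinate, with values in $[0,1]$, supported in the collars and equal to $1$ near the edges. Let $\varrho$ be a positive smooth function on $Q$ which equals $r$ near the vertices. Put
$$
\xi=\chi\,\xi_E+(1-\chi)\,\varrho\,(\partial_x+\partial_y).
$$
Then $\xi(x+y)>0$ on $Q$, and near each vertex $\xi$ is invariant under dilations.

Lift $\xi$ to $M^\circ$ by letting it act on the second factors. The lift is smooth, because $\xi$ is a product near the edges. It is complete, because it is invariant under dilations near the punctures. Let $\varphi_t$ be its flow, extended to $M$ by fixing the punctures, and put $g=\widehat G\varphi_1$.

The homeomorphism $g$ is isotopic to $\widehat G$, so $\spr(g)\geq(3+\sqrt5)/2$. It restricts to a diffeomorphism of $M^\circ$. Near each puncture, $g$ and $g^{-1}$ are positively homogeneous of degree one. Their derivatives are therefore bounded, and $g$ is bi-Lipschitz.

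Finally, $L=(x+y)\circ q$ extends continuously to $M$ and satisfies $L\circ g>L$ on $M^\circ$. So every point of $M^\circ$ is wandering, and $\Omega(g)$ consists of the four punctures.
\end{proof}

\end{document}
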